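\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Steady states and wall condensation]{Steady states and wall condensation for the kinetic Fokker-Planck equation with inelastic boundary conditions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behaviour of the kinetic Fokker-Planck equation in bounded domains whose walls reflect the particles with a restitution coefficient $0<r<1$. The noise supplies energy at a constant rate, and only the walls can remove it. For planar domains with analytic boundary we prove that a steady state exists if and only if the outer boundary is not convex, whatever the value of $r$. For analytic domains in any dimension $N\geq2$ we prove that there is a unique, globally attracting steady state if every complete geodesic of the boundary has negative normal curvature somewhere. In a convex domain, on the contrary, there is no steady state. All the mass condenses on the wall, and the energy grows like that of a free particle in dimension $N-1$. The critical value $r_c=\exp(-\pi/\sqrt3)$, which governs the uniqueness of solutions, plays no role in these results.
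\end{abstract}

\maketitle

\section{Introduction}

For a kinetic equation posed in a domain $\Omega$, the points $(x,v)$ with $x\in\partial\Omega$ and $v$ tangent to the wall form the so-called singular set. It has been understood since the work of Guo that this set limits the regularity of the solutions. For the Vlasov-Poisson system with elastic walls the favourable domains are the flat or convex ones, because in them the trajectories keep away from the singular set (cf. \cite{G}, \cite{HV}). We show here that for inelastic walls the singular set also decides the long time behaviour, and that convexity has the opposite effect: it drives all the mass towards this set.

We consider the equation studied on the half-line by Hwang, Jang and Vel\'azquez \cite{HJV}, now in a bounded connected domain $\Omega\subset\R^N$, $N\geq2$:
\begin{equation}
\partial_tP+v\cdot\nabla_xP=\Delta_vP,\qquad x\in\Omega,\ v\in\R^N,\ t>0. \label{FP}
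\end{equation}
Let $n=n(x)$ be the outer normal and $0<r<1$. The inelastic boundary condition is
\begin{equation}
P(x,v,t)=r^2P(x,v^*,t),\qquad v^*=v-(1+r)(v\cdot n)n,\qquad x\in\partial\Omega,\ v\cdot n>0. \label{BC}
\end{equation}
A particle which hits the wall keeps its tangential velocity and a fraction $r$ of its normal speed. The initial condition is
\begin{equation}
P(\cdot,\cdot,0)=P_0, \label{IC}
\end{equation}
where $P_0$ is a probability measure.

In one dimension the local theory is well understood. It follows from the work of McKean \cite{McK} that for $r<r_c=\exp(-\pi/\sqrt3)$ a particle makes infinitely many bounces and reaches the singular set in finite time. Cornell, Swift and Bray \cite{CSB} interpreted this as a localization of the particle at the wall. It was proved in \cite{HJV} (see also \cite{HJV2}) that the problem has a unique solution for $r_c<r\le1$, while for $r<r_c$ one can choose between trapping, partially trapping and nontrapping solutions. Bertoin \cite{Be} (for $r=0$) and Jacob \cite{J1}, \cite{J2} showed that Newton's law, with no force other than the noise and the collisions, defines a unique process, and that this process is not trapped. Throughout the paper, the word solution refers to the one selected by Newton's law (Definition \ref{DefSol}).

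The physical question behind this line of work is what happens after a long time. Does the loss of energy at the wall balance the heating by the noise, so that the particle reaches an equilibrium, or does the particle end up at the wall? For an interval this was discussed in \cite{BFG}, \cite{BK}, where analytical and numerical evidence was given for an equilibrium without localization. To our knowledge the question has not been treated in higher dimensions. In the plane we obtain the following complete answer. We denote by $S$ the outer component of $\partial\Omega$, and we say that $S$ is convex if it bounds a convex set.

\begin{theorem}\label{Th2D}
Let $\Omega\subset\R^2$ be a bounded connected domain with analytic boundary, and let $0<r<1$. The problem (\ref{FP}), (\ref{BC}) has a steady state if and only if $S$ is not convex.

(i) If $S$ is not convex, the steady state is unique, it has finite moments of all orders, and every solution converges to it in total variation.

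(ii) If $S$ is convex, the spatial distribution of every solution converges weakly to the normalized arc length on $S$. If the initial energy is finite, then $\int|v|^2dP(t)=2t+o(t)$.
\end{theorem}

This theorem follows from two results which hold in every dimension. In both we assume that $\partial\Omega$ is smooth and of \emph{finite type}, meaning that no straight line has a contact of infinite order with it. Analytic boundaries have this property. A geodesic of $\partial\Omega$ is called \emph{gliding} if its normal curvature is everywhere nonnegative, with the sign convention that makes it positive for a ball. It is called complete if it is defined for all times. A \emph{lossless ray} is a path along which a particle without noise can move without losing energy (Definition \ref{DefRay}).

\begin{theorem}\label{ThSteady}
Let $0<r<1$, and suppose that $\partial\Omega$ carries no complete gliding geodesic. Then there is a unique steady state $P_\infty$. It has finite moments of all orders, and $\|P(t)-P_\infty\|_{TV}\to0$ for every $P_0$. If $P_0$ is a Dirac mass, the convergence is faster than any power of $t$.

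If moreover the lengths of the lossless rays are bounded, there are $C,c>0$ such that
\begin{equation}
\sup_{P_0}\|P(t)-P_\infty\|_{TV}\le Ce^{-ct},\qquad P_\infty(|v|>R)\le Ce^{-cR^3}. \label{Unif}
\end{equation}
\end{theorem}

\begin{theorem}\label{ThCond}
Let $0<r<1$, and suppose that $S$ is convex. Then there is no steady state.

Suppose in addition that $\partial\Omega\setminus S$ carries no complete gliding geodesic, as is the case if $\Omega$ is convex or $N=2$. Let $(X_t,V_t)$ have the law $P(t)$. Then, for every $P_0$, as $t\to\infty$,
\begin{equation}
t^{3/4}\dist(X_t,S)\to0,\qquad t^{1/4}\,V_t\cdot n(X_t)\to0 \label{Cond}
\end{equation}
in probability, where $n$ is extended to a neighbourhood of the wall. Moreover $|V_t|^2/(2t)$ converges in law to a chi-square variable with $N-1$ degrees of freedom. If the initial energy is finite, then $\int|v|^2dP(t)=2(N-1)t+o(t)$.
\end{theorem}

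\begin{remark}
For $N\geq3$ these two theorems do not cover all domains, and we do not obtain a necessary and sufficient condition. Nonconvexity is not enough there, since a domain of revolution never has a steady state. On the other hand, Theorem \ref{ThSteady} applies to some domains which are arbitrarily $C^1$ close to a ball. Both facts are proved in Subsection \ref{Examples}.
\end{remark}

The mechanism is the following. A particle with a large speed $R$ which moves almost tangentially to a convex wall is pressed against it by a centrifugal force of order $R^2$. Since $r<1$, its bounces are quickly damped. From then on the wall removes only the energy that the noise feeds into the normal velocity, and the tangential velocity diffuses freely. At a concave part of the wall, instead, the particle takes off. The noise perturbs its flight, and it lands at an angle which costs much more energy than the noise has supplied in the meantime.

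The main tool in the proofs is a rescaling which turns a fast particle into a particle of unit speed driven by a noise of size $\eta=R^{-3/2}$. The main difficulty is that the energy which has to be compared with the loss at the wall is of order $\eta^2$ per unit length, so it is not seen in the limit $\eta\to0$. We therefore need two quantitative estimates. The first says that the collision which ends a free flight usually dissipates much more than $\eta^2$. The second says that a particle gliding on a convex wall exchanges much less than $\eta^2$ between its tangential and normal motions. The second estimate must remain valid where the curvature vanishes, and also when the bounces accumulate. It is proved path by path, without counting collisions.

The hypothesis of Theorem \ref{ThSteady} is modelled on the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}, whose kinetic versions can be found in \cite{HKL}. The energy used in Section \ref{Layer} is that of Guo's velocity lemma \cite{G}. One step there is a simple case of the uniqueness theorems for impact problems with analytic forces (cf. \cite{Pe}, \cite{Ba}). For other boundary conditions, decay with absorbing walls was proved in \cite{HVJ}, \cite{HJJ}, and the long time behaviour with friction and Maxwell-type walls was studied in \cite{CGMM}. The recent regularity theory of Kim and Weidner \cite{KW} covers superelastic walls, but not the condition (\ref{BC}).

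The paper is arranged as follows. Section \ref{Process} introduces the stochastic process associated to (\ref{FP})-(\ref{IC}) and its rescaling. The lower bound for the dissipation is proved in Section \ref{Dissipation}. Section \ref{Layer}, which is the most technical one, describes the boundary layer near a convex wall. The three theorems are proved in Section \ref{LongTime}.

\section{The stochastic process associated to the equation}\label{Process}

Unless otherwise stated, the constants $C,c>0$ depend only on $\Omega$, $r$ and the parameters fixed in each statement.

\subsection{Definition of some geometric objects.}

Let $\xi\in C^\infty(\R^N)$ coincide near $\partial\Omega$ with the signed distance to $\partial\Omega$, taken positive in $\Omega$. We extend the normal by $n=-\nabla\xi$ and we define
\[
G(x,v)=-\nabla^2\xi(x)(v,v).
\]
On tangent vectors $G$ is the second fundamental form of $\partial\Omega$. The geodesics of $\partial\Omega$ solve
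\begin{equation}
\gamma''=G(\gamma,\gamma')\nabla\xi(\gamma), \label{geod}
\end{equation}
and the gliding ones are those with $G(\gamma,\gamma')\geq0$. If $S$ is convex, all its geodesics are gliding.

\begin{definition}\label{DefRay}
A lossless ray is a $C^1$ curve $\gamma$ in $\overline\Omega$, with constant nonzero speed, such that $d\gamma'=\nabla\xi(\gamma)\,d\Lambda$ for a continuous nondecreasing function $\Lambda$ which increases only when $\gamma\in\partial\Omega$.
\end{definition}

A lossless ray contained in $\partial\Omega$ is a gliding geodesic. Indeed, differentiating $\gamma'\cdot\nabla\xi(\gamma)=0$ we find $d\Lambda=G(\gamma,\gamma')ds$.

The finite type assumption enters only through the next lemma.

\begin{lemma}\label{Type}
There is an integer $m\geq2$ with the following properties.

(i) For $x\in\R^N$, $\frac14\le|w|\le4$ and $t>0$, the set of $s\in[0,L]$ such that $\dist(x+sw,\partial\Omega)\le t$ has measure at most $C_Lt^{1/m}$.

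(ii) If $\gamma$ is a geodesic of $\partial\Omega$ with speed in $[\frac14,4]$ and $g=G(\gamma,\gamma')$, then $\|g\|_{C^{m+1}}\le C$ and $\sum_{j=0}^m|g^{(j)}|\geq c$ everywhere.
\end{lemma}

\begin{proof}
Consider the set of $(x,w)$, with $x\in\partial\Omega$ and $|w|=1$, for which $s\mapsto\xi(x+sw)$ vanishes at $0$ to an order greater than $m$. These sets are compact, they decrease with $m$, and their intersection is empty. We choose $m$ so that the set is empty.

We can then divide $[0,L]$ into a bounded number of intervals of two kinds. On the first kind the line stays at a fixed distance from $\partial\Omega$. On the second kind some derivative of $\xi(x+sw)$ of order $j\in\{1,\dots,m\}$ is bounded away from zero, so that $|\xi|\le t$ on a set of measure at most $Ct^{1/j}$. This gives (i).

If $g$ and its first $m$ derivatives vanished at a point, then by (\ref{geod}) the geodesic would differ from its tangent line by $O(s^{m+3})$. This line would have a contact of order greater than $m$. Hence (ii) follows by compactness.
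\end{proof}

\subsection{Definition of the solutions.}

The phase space is
\[
\cX=(\Omega\times\R^N)\cup\{(x,v):x\in\partial\Omega,\ v\cdot n(x)\le0\}.
\]

\begin{definition}\label{DefSol}
A reflected Langevin process is a c\`adl\`ag process $Z=(X,V)$ in $\cX$, adapted to a filtration for which $B$ is a Brownian motion in $\R^N$, such that $dX=Vdt$ and
\begin{equation}
V_t=V_0+\sqrt2B_t+\int_{(0,t]}\nabla\xi(X_s)\,dA_s,\qquad A_t=(1+r)\sum_{0<s\le t,\ X_s\in\partial\Omega}V_{s-}\cdot n(X_s)<\infty. \label{SDE}
\end{equation}
The solution $P(t)$ of (\ref{FP})-(\ref{IC}) is the law of $Z_t$ when $Z_0$ has the law $P_0$. A steady state is a probability measure for which this solution is constant in time.
\end{definition}

The terms of the sum are nonnegative, because $X$ stays in $\overline\Omega$. By It\^o's formula,
\[
\frac{d}{dt}\int\varphi\,dP=\int(v\cdot\nabla_x\varphi+\Delta_v\varphi)\,dP
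\]
for every smooth compactly supported $\varphi$ with $\varphi(x,v)=\varphi(x,v^*)$ for $x\in\partial\Omega$, $v\cdot n>0$. This is the weak form of (\ref{FP}), (\ref{BC}). The semimartingale $V\cdot\nabla\xi(X)$ vanishes at almost every time at which $X\in\partial\Omega$, so by the occupation times formula these times have measure zero. In this sense the solution is nontrapping.

We use the following result of Jacob, proved in \cite{J1} for $r\geq r_c$ and in \cite{J2} for $r<r_c$. The essential case is the initial condition $(0,0)$, since the solution is determined by $B$ until it reaches this point.

\begin{theorem}\label{Jacob}
For $\Omega=(0,\infty)$ and any initial condition in $\cX$, the problem (\ref{SDE}) has a weak solution, and this solution is unique in law.
\end{theorem}

The extension to smooth domains is a standard localization.

\begin{proposition}\label{WP}
For any initial condition in $\cX$ a reflected Langevin process exists and is unique in law. It has the strong Markov property.
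\end{proposition}

\begin{proof}
Near a point of $\partial\Omega$ we complete $e_0=\nabla\xi$ to a smooth orthonormal frame $e_0,\dots,e_{N-1}$. Let $V^i=V\cdot e_i(X)$ and $dB^i=e_i(X)\cdot dB$. Then $(B^0,\dots,B^{N-1})$ is a Brownian motion, and the problem becomes
\[
dX=\sum_iV^ie_i(X)dt,\qquad dV^0=\sqrt2dB^0+q_0dt+dA,\qquad dV^i=\sqrt2dB^i+q_idt\quad(i\geq1),
\]
with smooth functions $q_i(X,V)$. These are bounded until $X$ leaves the chart or $|V|$ exceeds a given level, and up to that time Girsanov's theorem removes them. The pair $(\xi(X),V^0)$ then solves the problem of Theorem \ref{Jacob}, and we continue it by a solution of that problem after the stopping time.

The process $B^0$ remains a Brownian motion when the whole paths of $B^1,\dots,B^{N-1}$ are added to the initial $\sigma$-field. Hence Theorem \ref{Jacob} also determines the conditional law of $(\xi(X),V^0)$ given these paths. This determines the law of $(V^0,\dots,V^{N-1})$, and $X$ is obtained by solving the first equation. Read backwards, the argument gives local existence. The local solutions are patched in the usual way, and (\ref{tail}) below excludes explosion. The strong Markov property follows from uniqueness in law (cf. \cite{SV}, Chapter 6).
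\end{proof}

\subsection{Energy estimates and positivity.}

We denote the energy dissipated at the wall by
\[
D_t=(1-r^2)\sum_{0<s\le t,\ X_s\in\partial\Omega}(V_{s-}\cdot n(X_s))^2.
\]
It\^o's formula gives
\begin{equation}
|V_t|^2=|V_0|^2+2Nt+2\sqrt2\int_0^tV\cdot dB-D_t. \label{energy}
\end{equation}
For fixed $t,\mu>0$, the function $\phi(v)=\exp(\mu\sqrt{t+|v|^2})$ does not increase in collisions, and $\Delta\phi\le(\mu^2+N\mu t^{-1/2})\phi$. The maximal inequality for supermartingales, with $\mu=\lambda/(2t)$, yields
\begin{equation}
\PP\Big(\sup_{s\le t}|V_s|\geq|V_0|+\lambda\Big)\le Ce^{-c\lambda^2/t}. \label{tail}
\end{equation}
In particular all the moments of $\sup_{s\le 2}|V_s|$ and of $D_2^{1/2}$ are bounded by a constant times the corresponding power of $1+|V_0|$.

\begin{lemma}\label{Minor}
Let $\varrho\geq1$, and let $K\subset\Omega\times\R^N$ be compact. There is $c>0$ such that, for every initial state with $|v|\le\varrho$, the law of $Z_1$ is at least $c$ times the Lebesgue measure on $K$.
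\end{lemma}

\begin{proof}
The process killed at $\partial\Omega$ has a continuous and strictly positive transition density on $\Omega\times\R^N$ (cf. \cite{LRR}). It is therefore enough to find $\tau<1$ and a compact subset of $\Omega\times\R^N$ which contains $Z_\tau$ with a probability bounded from below. If $x$ is at a fixed distance from the wall, this follows from (\ref{tail}).

If $x$ is close to the wall, we add the force $10\varrho\tau^{-1}\nabla\xi(X)$ during $[0,\tau]$ by a Girsanov transformation, whose density has a bounded second moment. Let $\tau$ be small. Under the new measure, with probability at least $\frac12$, we have $|V|\le C\varrho$ on $[0,\tau]$, and the martingale part of $U=V\cdot\nabla\xi(X)$ is bounded by $\varrho$. Since collisions increase $U$, we get $U_t\geq-3\varrho+10\varrho t/\tau$. Hence $\xi(X_\tau)\geq2\varrho\tau$.
\end{proof}

\subsection{The rescaled problem to be considered.}

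For $R>0$ we set
\[
x(s)=X_{s/R},\qquad w(s)=\frac{V_{s/R}}R,\qquad\beta(s)=\frac{\sqrt2B_{s/R}}R,\qquad\eta=R^{-3/2}.
\]
Then $\beta$ is $\sqrt2\eta$ times a Brownian motion. The pair $(x,w)$ solves (\ref{SDE}) with $\beta$ in the place of $\sqrt2B$, and its dissipation is $D(s)=R^{-2}D_{s/R}$. For any continuous function $\beta$ with $\beta(0)=0$, a solution of this deterministic problem will be called a \emph{trajectory with forcing $\beta$}.

When the process starts with speed $R$, we write
\[
\sigma=\inf\{t:|V_t|\notin(R/2,2R)\}.
\]
If $S$ is convex, we put $S_*=S$ and we define the set of almost gliding states by
\[
\cG_\delta=\Big\{(x,v)\in\cX:\ v\neq0,\ \dist(x,S)+\frac{|v\cdot\nabla\xi(x)|}{|v|}\le\delta^3\Big\}.
\]
If $S$ is not convex, $S_*$ and $\cG_\delta$ are empty. In both cases $\theta$ denotes the hitting time of $\cG_\delta$.

\section{Dissipation of energy at large velocities.}\label{Dissipation}

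The result of this section is that a fast particle either starts to glide on $S_*$ or loses energy at a large rate. Its proof is completed in Subsection \ref{EndDiss}.

\begin{proposition}\label{PropDiss}
Suppose that $\partial\Omega\setminus S_*$ carries no complete gliding geodesic. Let $\delta>0$ and $b=3/(2m)$. For every initial state with $R=|v|$ sufficiently large,
\begin{equation}
\PP(\theta>\tfrac12)+\PP(\sigma\le1)\le CR^{-b}\big(1+\EE D_{\sigma\wedge1}\big). \label{Diss}
\end{equation}
\end{proposition}

\subsection{Limits of trajectories which do not lose energy.}

\begin{lemma}\label{Compact}
Consider trajectories on $[0,L]$ with $\frac12\le|w(0)|\le2$.

(i) If $\sup|\beta|$ is small enough, then $|w|\le4$, $A(L)\le C_L$ and
\begin{equation}
\big||w(s)|^2-|w(0)|^2+D(s)\big|\le C_L\sup|\beta|,\qquad0\le s\le L. \label{pathenergy}
\end{equation}

(ii) If $\sup|\beta_j|\to0$ and $D_j(L)\to0$, then a subsequence of $(x_j,w_j)$ converges uniformly to $(\gamma,\gamma')$, where $\gamma$ is a lossless ray.
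\end{lemma}

\begin{proof}
The function $\tilde w=w-\beta$ is the sum of its jumps. Therefore
\[
d\big(\tilde w\cdot\nabla\xi(x)\big)=\nabla^2\xi(x)(\tilde w,w)ds+dA,\qquad d|\tilde w|^2=-dD-2\beta\cdot\nabla\xi(x)\,dA.
\]
As long as $|w|\le4$, the first identity gives $A\le C_L$, and then the second gives (\ref{pathenergy}). Since $|w|$ has no upward jumps, it cannot reach the value $4$ if $\sup|\beta|$ is small. This proves (i).

For (ii) we may assume that $x_j$ converges uniformly to a curve $\gamma$. By (\ref{pathenergy}) we may also assume that $|w_j|$ converges uniformly to a constant. We claim that the $A_j$ are asymptotically equicontinuous. Otherwise, along a subsequence, $A_j$ increases by at least $\lambda>0$ on intervals $[s_j,s_j']$ which shrink to a point $s_0$, and $\gamma(s_0)\in\partial\Omega$. The jumps of $A_j$ are at most $CD_j(L)^{1/2}\to0$. Hence, up to an error which tends to zero, $w_j$ takes all the values
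\[
w_j(s_j)+t\nabla\xi(\gamma(s_0)),\qquad0\le t\le\lambda.
\]
This is impossible, because the points of a segment cannot all have the same norm. Thus a subsequence of $A_j$ converges uniformly to a continuous function $\Lambda$, and we can pass to the limit in the equation for $w_j$.
\end{proof}

\subsection{The first collision after a free flight.}

The next lemma is obtained by an estimate of Kac-Rice type. Let $L_1=4(\operatorname{diam}\Omega+1)$.

\begin{lemma}\label{Flight}
Let $d_0>0$. Suppose that the rescaled process starts from $(x,w)$ with $\dist(x,\partial\Omega)\geq d_0$ and $\frac14\le|w|\le4$. If $\eta$ is small enough, depending on $d_0$, then
\[
\PP\big(D(L_1)\geq(1-r^2)\eta^{2-1/m}\big)\geq\tfrac34.
\]
\end{lemma}

\begin{proof}
Until its first collision, at a time $\tau$, the position coincides with $Y(s)=x+sw+\int_0^s\beta$. With probability tending to one, $d_0/5\le\tau\le L_1$. Let $\mu=\eta^{1-1/(2m)}$, and let $F$ be the event that $\tau$ lies in this interval and $|Y'(\tau)\cdot n|<\mu$. It is enough to prove that $\PP(F)\to0$.

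On $F$, for all small $\eps$, we have $\dist(Y(s),\partial\Omega)\le\mu\eps$ on $[\tau,\tau+\eps]$. By Fatou's lemma,
\[
\PP(F)\le\liminf_{\eps\to0}\frac1\eps\int_{d_0/5}^{L_1+1}\PP\big(\dist(Y(s),\partial\Omega)\le\mu\eps\big)ds=2\mu\int_{d_0/5}^{L_1+1}\int_{\partial\Omega}q_s\,d\mathcal H^{N-1}ds,
\]
where $q_s$ is the density of $Y(s)$. This density is Gaussian, with mean $x+sw$ and covariance $\frac23\eta^2s^3I$. Its integral over $\partial\Omega$ is at most
\[
C\eta^{-1}\exp\big(-c\dist(x+sw,\partial\Omega)^2/\eta^2\big).
\]
By Lemma \ref{Type} (i), the integral of this exponential in $s$ is at most $C\eta^{1/m}$. Hence $\PP(F)\le C\eta^{1/(2m)}$.
\end{proof}

\subsection{End of the proof of Proposition \ref{PropDiss}.}\label{EndDiss}

There is $L_0$ such that no gliding geodesic of $\partial\Omega\setminus S_*$ has length $L_0/2$. Otherwise a limit of longer and longer ones would be complete.

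We claim that there is $d_0>0$ such that every trajectory on $[0,L_0]$ with $\frac12\le|w(0)|\le2$ and $\sup|\beta|\le d_0$ does at least one of the following: it meets $\cG_\delta$, it dissipates at least $d_0$, or it reaches the distance $d_0$ from the wall. If the claim were false, Lemma \ref{Compact} would give a sequence of trajectories which avoid $\cG_\delta$ and converge to a lossless ray contained in $\partial\Omega$. This ray is a gliding geodesic of length at least $L_0/2$, so it lies in $S_*$. The trajectories would then meet $\cG_\delta$, a contradiction.

We take $d_0$ small. If the third alternative occurs first, the speed at that moment is in $[\frac14,4]$ by (\ref{pathenergy}), and Lemma \ref{Flight} applies. We now return to the original variables, with $h=(L_0+L_1)/R$ and $R$ large. From any state with speed in $(R/2,2R)$, with probability at least $\frac12$, the process either meets $\cG_\delta$ within time $h$ or dissipates in that time at least
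\[
(1-r^2)R^2\eta^{2-1/m}=(1-r^2)R^{b-1}.
\]
Let $\tau=\theta\wedge\sigma$. The Markov property and Markov's inequality give, for every integer $j\geq0$,
\[
\tfrac12\PP(\tau>jh)\le\PP\big(jh<\tau\le(j+1)h\big)+CR^{1-b}\,\EE\big(D_{\sigma\wedge(j+1)h}-D_{\sigma\wedge jh}\big).
\]
We sum over the $j$ with $(j+1)h\le\frac12$, whose number is at least $cR$, and we obtain
\[
\PP(\tau>\tfrac12)\le CR^{-1}+CR^{-b}\,\EE D_{\sigma\wedge1}.
\]
Finally, $\big||V_\sigma|^2-R^2\big|\geq\frac34R^2$, while the martingale in (\ref{energy}), stopped at $\sigma\wedge1$, has variance at most $CR^2$. Hence $\PP(\sigma\le1)\le CR^{-2}(1+\EE D_{\sigma\wedge1})$. Since $b<1$, (\ref{Diss}) follows. \qed

\section{The boundary layer near a convex wall.}\label{Layer}

In this section $S$ is convex. We write $U=V\cdot\nabla\xi(X)$, and $V^\top=V-U\nabla\xi(X)$ for the tangential velocity. While $X$ is close to $S$,
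\begin{align}
d(U^2)&=2dt+2\sqrt2\,U\nabla\xi\cdot dB-2U\,G(X,V)dt-dD, \label{normal}\\
d|V^\top|^2&=2(N-1)dt+2\sqrt2\,V^\top\cdot dB+2U\,G(X,V)dt. \label{tangential}
\end{align}
The term $UG$ is the exchange of energy between the two motions. We will show that it is negligible. We fix
\[
a=\frac1{9(m+1)}.
\]

\begin{proposition}\label{PropLayer}
Let $\delta>0$ be small enough. Suppose that $Z_0\in\cG_\delta$ and that $R=|V_0|$ is large enough, depending on $\delta$. Then the following holds outside an event of probability at most $e^{-R^a}$. For $0\le t\le\sigma\wedge R^3$,
\begin{equation}
\dist(X_t,S)+\frac{|U_t|}R\le\delta, \label{coarse}
\end{equation}
and for $1/R\le s\le t\le\sigma\wedge R^3$,
\begin{equation}
\dist(X_t,S)+\frac{|U_t|}R\le R^{-\frac32-a},\qquad\Big|\int_s^tU\,G(X,V)\Big|\le R^{-a}(1+t-s). \label{fine}
\end{equation}
\end{proposition}

The proof uses two deterministic lemmas.

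\subsection{A one-dimensional bouncing problem.}

We first consider a ball which bounces under a strong variable gravity $g$. The gravity is allowed to vanish, but it must be close to a polynomial.

\begin{lemma}\label{Ball}
There are $K\geq1$ and $0<\eps_0\le1$, depending only on $r$ and $m$, with the following property. Let $g\in C^1[0,1]$ satisfy $g\geq0$ and $\max g=K$, and let $g$ be within $\eps_0$ in $C^1$ of a polynomial of degree at most $m$. Let $0\le s_0<1$. Suppose that on $[s_0,1]$ we have $z\geq0$, $z'=u$, $|u|\le1$ and
\[
u(s)=u(s_0)-\int_{s_0}^sg+e(s)+A(s),\qquad A(s)=(1+r)\sum_{s_0<s'\le s,\ z(s')=0}|u(s'-)|,
\]
where $e$ is continuous and $|e|\le\eps_0$. If $s_0=0$, or if $z(s_0)+|u(s_0)|\le\eps_0$, then
\[
z(1)+|u(1)|\le\tfrac12.
\]
\end{lemma}

\begin{proof}
Let $\tilde u=u-e$. A collision increases $\tilde u^2/2$ by at most $\eps_0\Delta A$. Therefore
\[
d\big(\tfrac12\tilde u^2+gz\big)\le g'z\,ds+\eps_0(g\,ds+dA).
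\]
Also $A(t)-A(s)\le2\sup_{[s,t]}|u|+2\eps_0+\int_s^tg$. Thus $H=\frac12u^2+gz$ satisfies, for $s<t$,
\begin{equation}
H(t)\le H(s)+\int_s^tg'z+C\eps_0\Big(\eps_0+\sup_{[s,t]}|u|+\int_s^tg\Big), \label{H}
\end{equation}
with an absolute constant $C$. The same holds with $H(t-)$ on the left. Since $g$ is close to a polynomial, $|g'|\le C_1K$ with $C_1=C_1(m)\geq1$. Hence $g\geq K/2$ on an interval $J\subset[0,1]$ of length $1/(2C_1)$.

\emph{Step 1. The bounces are damped in $J$.} Let $s_0=0$ and $0<\mu<1$. We show that, if $K$ is large and $\eps_0/\mu$ is small, both in terms of $r$ and $m$ only, there is $s_1\in J$ with $z(s_1)=0$ and $|u(s_1)|\le\mu$.

In an interval of length $\ell$ contained in $J$ and without collisions, $u$ decreases by at least $K\ell/2-2\eps_0$. Since $|u|\le1$, the height $z$ vanishes within a time $8/K$ from the beginning of $J$.

Consider a flight in $J$ which starts from $z=0$ with velocity $u_0\in(\mu,1]$. Its duration is at most $8u_0/K$, its height is at most $4u_0^2/K$, and $|u|\le10u_0$ during it. By (\ref{H}) it ends with a speed whose square is at most
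\[
u_0^2\big(1+64C_1/K+C\eps_0/\mu\big).
\]
Hence the next flight starts with a velocity at most $qu_0$, where $q=(1+r)/2$. The total time needed to bring the starting velocity below $\mu$ is at most $8/K+8/(K(1-q))$. This is less than the length of $J$ if $K$ is large. We now fix $K$.

\emph{Step 2. The ball stays at rest.} Suppose that the lemma fails for a sequence of examples $(g_j,z_j,u_j)$ with $\eps_0\to0$. By Step 1, or by the hypothesis at $s_0$, there are times $s_j$ with $z_j(s_j)+|u_j(s_j)|\to0$. We redefine $z_j$ to be constant on $[0,s_j]$. Along a subsequence, $g_j$ converges in $C^1$ to a nonnegative polynomial $g$, and $z_j$ converges uniformly to a Lipschitz function $z\geq0$ with $z(0)=0$. By (\ref{H}) and weak lower semicontinuity,
\begin{equation}
\tfrac12z'(t)^2+g(t)z(t)\le\int_0^tg'z\qquad\text{for almost every }t. \label{limitH}
\end{equation}

We claim that $z\equiv0$. If not, let $[0,s_2]$, with $s_2<1$, be the largest initial interval on which $z$ vanishes. The polynomial $g$ is monotone on some interval $[s_2,s_3]$. If it is nonincreasing, (\ref{limitH}) gives $z'=0$ there. If it is nondecreasing, let $M(t)=\max_{[s_2,t]}z$. At almost every $t\in[s_2,s_3]$ with $z(t)=M(t)$ we have
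\[
\tfrac12z'(t)^2\le\big(g(t)-g(s_2)\big)M(t)-g(t)M(t)\le0.
\]
Hence $M'=0$ almost everywhere. In both cases $z=0$ on $[s_2,s_3]$, which contradicts the choice of $s_2$.

Therefore $z_j\to0$ uniformly, and (\ref{H}) on $[s_j,1]$ gives $u_j(1)\to0$. This contradicts the choice of the examples.
\end{proof}

\subsection{Comparison with the geodesics of the wall.}

We now consider trajectories with $\frac12\le|w|\le2$ whose forcing satisfies
\begin{equation}
|\beta(s)-\beta(s')|\le\eta^{1-a}|s-s'|^{1/3}\qquad\text{for }|s-s'|\le2. \label{good}
\end{equation}
We decompose them near $S$ by setting
\[
z=\dist(x,S),\qquad\nu=\nabla\xi(x),\qquad u=w\cdot\nu,\qquad y=x-z\nu,\qquad p=w-u\nu.
\]
Thus $y\in S$, and $p$ is tangent to $S$ at $y$.

\begin{lemma}\label{Halving}
There are $\Theta_0,\eta_0,C_2>0$ with the following property. Let $\eta\le\eta_0$, $\eta^{1+2a}\le\Theta\le\Theta_0$ and $h_\Theta=C_2\Theta^{1/(m+1)}$. Suppose that $z+|u|\le\Theta$ on an interval $I=[s_0,s_1]$ of length at most $2$. Let $\gamma$ be the geodesic of $S$ with $(\gamma,\gamma')(s_0)=(y,p)(s_0)$, and let $g=G(\gamma,\gamma')$. Then
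\begin{equation}
|G(x,w)-g|\le C(\Theta+\eta^{1-a})\qquad\text{on }I. \label{Gg}
\end{equation}
If $s\in I$, and if either $s\geq s_0+h_\Theta$ or $z(s_0)+|u(s_0)|\le\Theta^3$, then
\begin{equation}
z(s)+|u(s)|\le\tfrac12\Theta,\qquad z(s)\big(g(s)+\Theta\big)\le C\Theta^2. \label{half}
\end{equation}
\end{lemma}

\begin{proof}
The collisions do not affect $(y,p)$, and we have
\begin{align*}
dy&=\big(p-z\nabla^2\xi(x)w\big)ds,\\
dp&=d\beta-\nu\,(\nu\cdot d\beta)+G(x,w)\nu\,ds-u\nabla^2\xi(x)w\,ds,\\
du&=\nu\cdot d\beta-G(x,w)ds+dA.
\end{align*}
The integrals against $d\beta$ have Lipschitz integrands and are defined by integration by parts. On an interval of length $h\le2$ they are bounded by $C\eta^{1-a}h^{1/3}$. Comparing the first two equations with (\ref{geod}) and using Gronwall's lemma, we obtain
\[
|y-\gamma|+|p-\gamma'|\le C(\Theta+\eta^{1-a})\qquad\text{on }I,
\]
and (\ref{Gg}) follows. The third equation then reads $du=-g\,ds+de+dA$, where $e$ is continuous and its oscillation on an interval of length $h$ is at most $C\eta^{1-a}h^{1/3}+C\Theta h$.

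The function $g$ is nonnegative and is defined for all times. By Lemma \ref{Type} (ii), on an interval of small length $h$ we have $\max g\geq ch^m$. Moreover, $g$ differs there from its Taylor polynomial of degree $m$ by $O(h^{m+1})$, and the derivatives differ by $O(h^m)$. Given $s$, we define $h$ by
\begin{equation}
h\max_{[s-h,s]}g=K\Theta, \label{defh}
\end{equation}
with $K$ as in Lemma \ref{Ball}. Then $c\Theta\le h\le h_\Theta\le1$, for a suitable $C_2$ and for $\Theta_0$ small.

We map $[s-h,s]$ onto $[0,1]$, and we divide $u$ and $e$ by $\Theta$, $z$ by $\Theta h$, and $g$ by $\Theta/h$. The rescaled $g$ has maximum $K$ and is within $Ch$ in $C^1$ of a polynomial of degree at most $m$. Since $h^{1/3}\le C\Theta^{3a}$ and $\Theta\geq\eta^{1+2a}$, the oscillation of the rescaled $e$ is at most
\[
C\eta^{1-a}\Theta^{3a-1}+Ch\le C\eta^{6a^2}+Ch_\Theta.
\]
If $s-h<s_0$, we are in the second case of the statement, and the rescaled value of $z+|u|$ at $s_0$ is at most $C\Theta$. All these quantities are smaller than $\eps_0$ if $\Theta_0$ and $\eta_0$ are small. Lemma \ref{Ball} then gives
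\[
\frac{z(s)}{\Theta h}+\frac{|u(s)|}\Theta\le\frac12.
\]
Together with $h\le1$ and $hg(s)\le K\Theta$, this proves (\ref{half}).
\end{proof}

\subsection{End of the proof of Proposition \ref{PropLayer}.}

We rescale with $R=|V_0|$. The $\frac13$-H\"older seminorm of a Brownian motion on a bounded interval has Gaussian tails. Hence (\ref{good}) holds on the whole rescaled interval $[0,R^4]$, except on an event of probability at most $CR^4\exp(-cR^{3a})\le e^{-R^a}$. The rest of the proof is deterministic. It is enough to work before the time $\sigma$, since $z+|u|$ has no upward jumps.

Let $\delta\le\Theta_0$ be so small that $\sum_{k\geq0}h_{2^{-k}\delta}\le\frac12$. We have $z(0)+|u(0)|\le\delta^3$. Suppose that $z+|u|$ reaches the value $\delta$ for the first time at $s$. Lemma \ref{Halving}, applied on $[\max(0,s-1),s]$ with $\Theta=\delta$, gives $z(s)+|u(s)|\le\delta/2$, which is absurd. This proves (\ref{coarse}).

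By the same lemma, if $\eta^{1+2a}\le\Theta\le\delta$ and $z+|u|\le\Theta$ from a time $s_0$ on, then $z+|u|\le\Theta/2$ from the time $s_0+h_\Theta$ on. Iterating, we obtain
\[
z+|u|\le\Theta_*:=\eta^{1+2a}\qquad\text{from the time }\tfrac12\text{ on}.
\]
This implies the first inequality in (\ref{fine}).

Let now $1\le s\le t\le s+1$. We apply Lemma \ref{Halving} on $[s-\frac12,t]$ with $\Theta=\Theta_*$. Using (\ref{Gg}), integrating $ug=z'g$ by parts, and then using (\ref{half}), we find
\[
\Big|\int_s^tu\,G(x,w)\Big|\le C\Theta_*\eta^{1-a}+C\Theta_*^2\Big(1+\int_s^t\frac{|g'|}{g+\Theta_*}\Big).
\]
By Lemma \ref{Type} (ii), $[s,t]$ is the union of a bounded number of intervals on each of which some $g^{(j)}$, $0\le j\le m$, is bounded away from zero. If $j=0$, the last integrand is bounded. If $j\geq1$, Rolle's theorem shows that $g$ has at most $j$ intervals of monotonicity there. The last integral is therefore at most $C\log(1/\Theta_*)$, and the right-hand side is at most $C\eta^{2+a}$.

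We add these bounds over consecutive unit intervals and return to the original variables. For $1/R\le s\le t$ this gives
\[
\Big|\int_s^tU\,G(X,V)\Big|\le CR^2\eta^{2+a}\big(1+R(t-s)\big)\le CR^{-3a/2}(1+t-s),
\]
which completes the proof of (\ref{fine}). \qed

\section{Long time asymptotics for the original problem.}\label{LongTime}

\subsection{The case without gliding geodesics. Existence of a steady state.}

We use the following case of Theorem 3.6 of Jarner and Roberts \cite{JR}.

\begin{theorem}\label{Harris}
Let $\Pi$ be an irreducible aperiodic Markov kernel, and let $k\geq2$. Suppose that a finite function $W\geq1$ satisfies $\Pi W\le W-cW^{1-1/k}+C\mathbf 1_E$, where $E$ is a set on which $\Pi$ is bounded below by a fixed nonzero measure. Then $\Pi$ has a unique invariant probability measure $\pi$. Moreover $\int W^{1-1/k}d\pi<\infty$, and $j^{k-1}\|\Pi^j(\zeta,\cdot)-\pi\|_{TV}\to0$ as $j\to\infty$ for every state $\zeta$.
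\end{theorem}

\begin{proof}[Proof of Theorem \ref{ThSteady}]
The hypothesis implies that $S$ is not convex, so $\theta=\infty$. Proposition \ref{PropDiss} then gives $\EE D_{\sigma\wedge1}\geq cR^b$ for large $R=|v|$. Let $k\geq2$ be an integer. A collision at a time $s\le\sigma$ decreases $|V|^{2k}$ by at least $(R/2)^{2k-2}\Delta D_s$. By It\^o's formula and (\ref{tail}),
\[
\EE|V_1|^{2k}\le R^{2k}+C_kR^{2k-2}-c_kR^{2k-2+b}.
\]
Together with Lemma \ref{Minor}, this shows that Theorem \ref{Harris} applies to the law $\Pi$ of $Z_1$, with $W=1+|v|^{2k}$ and $E=\{|v|\le\varrho_k\}$ for a large $\varrho_k$.

Let $P_\infty$ be the invariant measure of $\Pi$. Its evolution at any time $t$ is again invariant for $\Pi$, so $P_\infty$ is a steady state, and it is the only one. The distance $\|P(t)-P_\infty\|_{TV}$ is nonincreasing in $t$. Since $k$ is arbitrary, we obtain the moment bounds and the rate for Dirac masses. Convergence for general $P_0$ follows by dominated convergence.

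Suppose now that no lossless ray has length $L$. By Lemma \ref{Compact} there are $q<1$ and $d_0>0$ such that $|w(L)|\le q$ for every trajectory with $|w(0)|=1$ and $\sup|\beta|\le d_0$. Thus, from any state,
\begin{equation}
\PP\big(|V_{L/|v|}|>q|v|\big)\le Ce^{-c|v|^3}. \label{cool}
\end{equation}
Let $R\geq1$ and $L'=2L/(1-q)$. We apply (\ref{cool}) repeatedly, until the speed is at most $R/2$ or one step fails. The successive speeds are larger than $R/2$ and decrease at least geometrically. Hence the total duration is at most $L'/R$, and the probability of a failure is at most $Ce^{-cR^3}$. By (\ref{tail}), the probability that the speed then climbs to $R$ before the time $L'/R$ is also at most $Ce^{-cR^3}$. By the Markov property we conclude that, for every initial state,
\[
\PP(|V_t|>R)\le Ce^{-cR^3}\qquad\text{if }t\geq L'/R.
\]
This gives the second estimate in (\ref{Unif}). Combined with Lemma \ref{Minor}, it also shows that the law of $Z_2$ is bounded below by a nonzero measure which does not depend on the initial state. The first estimate in (\ref{Unif}) follows from Doeblin's theorem.
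\end{proof}

\subsection{The case of a convex outer wall. Nonexistence of steady states.}

We assume from now on that $S$ is convex. We will compare $|V|^2$ with the solution of
\begin{equation}
dQ=2(N-1)dt+\sqrt{8Q}\,dW, \label{BESQ}
\end{equation}
where $W$ is a scalar Brownian motion. This solution is unique in law. It is the squared norm of a Brownian motion in $\R^{N-1}$ with variance $2t$ in each coordinate.

\begin{lemma}\label{Steps}
There are $\delta,c_0,R_0>0$ such that the following holds if $Z_0\in\cG:=\cG_\delta$ and $R=|V_0|\geq R_0$.

(i) With probability at least $\frac3{10}$ we have $\sigma\geq c_0R^2$, $|V_\sigma|=2R$ and $Z_\sigma\in\cG$.

(ii) Outside an event of probability at most $2e^{-R^a}$, we have $\sigma>2$, the estimates (\ref{fine}) hold up to the time $2$, and $Z_t\in\cG$ for $1/R\le t\le2$. The time $2$ can be replaced by any fixed time, if $R$ is large enough.

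(iii) $\EE|D_2-D_1-2|\le CR^{-a}$.
\end{lemma}

\begin{proof}
By (\ref{tangential}) and Proposition \ref{PropLayer}, outside an event of probability $e^{-R^a}$,
\begin{equation}
\Big||V_t|^2-R^2-2(N-1)t-2\sqrt2\int_0^tV^\top\cdot dB\Big|\le C\delta R^2+2R^{-a}(1+t) \label{approx}
\end{equation}
for $t\le\sigma\wedge R^3$, and also $|V^\top|^2=|V|^2+O(\delta^2R^2)$. The constant $C$ does not depend on $\delta$. In particular, the integral of $UG$ over $[0,1/R]$ has been estimated by means of (\ref{coarse}).

Consider the process $R^{-2}|V_{R^2t}|^2$, continued after the time $R^{-2}\sigma$ by a solution of (\ref{BESQ}). Take any sequence of initial states along which $\delta\to0$ and $R\to\infty$, with $R$ large enough for Proposition \ref{PropLayer}. By (\ref{approx}) these processes are tight, and their limits solve (\ref{BESQ}) with $Q(0)=1$. The exit time and the exit point from $(\frac14,4)$ are almost surely continuous functionals of $Q$. Now $\sqrt Q$ is a multiple of a Brownian motion plus a nonnegative drift, so it leaves $(\frac12,2)$ through $2$ with probability at least $\frac13$. Its exit time is almost surely positive and finite. Since $\frac13>\frac3{10}$, this gives (i) for suitable $\delta$, $c_0$ and $R_0$. The condition $Z_\sigma\in\cG$ follows from (\ref{fine}).

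If $\delta$ is small, (\ref{approx}) holds and $\sigma\le2$, then the stochastic integral in (\ref{approx}) has absolute value at least $cR^2$ at the time $\sigma$. Its quadratic variation is at most $CR^2$, so this has probability at most $2e^{-cR^2}$. This proves (ii), and the argument works for any fixed time.

On the event in (ii) we have $|U|\le R^{-1/2}$ on $[1,2]$, and (\ref{normal}) gives
\[
D_2-D_1-2=U_1^2-U_2^2-2\int_1^2UG\,dt+2\sqrt2\int_1^2U\mathbf 1_{\{|U|\le R^{-1/2}\}}\nabla\xi\cdot dB.
\]
The first three terms are bounded by $CR^{-a}$ on this event, and the last one has $L^2$ norm at most $CR^{-1/2}$. On the complementary event we use the Cauchy-Schwarz inequality and $\EE D_2^2\le CR^4$. This proves (iii).
\end{proof}

In the rest of the paper $\delta$ is fixed as in this lemma.

\begin{proposition}\label{Escape}
For every initial distribution and every $\varrho\geq1$,
\begin{equation}
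\sum_{j=0}^T\PP(|V_j|\le\varrho)=o(T)\qquad\text{as }T\to\infty. \label{escape}
\end{equation}
In particular there is no steady state.
\end{proposition}

\begin{proof}
By Lemma \ref{Minor}, from any state with $|v|\le\varrho$ we have $Z_1\in\cG$ and $|V_1|\geq\max(R_0,2\varrho)$ with probability at least $c=c(\varrho)>0$. We then apply Lemma \ref{Steps} (i) $k$ times. With probability at least $c(3/10)^k$, the speed remains larger than $\varrho$ during the interval $[1,1+c_04^{k-1}]$.

Let $F_j$ be the event that $|V_j|\le\varrho$ and that $|V|>\varrho$ on $[j+1,j+1+c_04^{k-1}]$. If $F_j$ and $F_{j'}$ both occur and $j<j'$, then $j'-j>c_04^{k-1}$. Therefore
\[
c\Big(\frac3{10}\Big)^k\sum_{j=0}^T\PP(|V_j|\le\varrho)\le\sum_{j=0}^T\PP(F_j)\le1+\frac T{c_04^{k-1}}.
\]
We divide by $T$, let $T\to\infty$, and then let $k\to\infty$. Since $4\cdot\frac3{10}>1$, we obtain (\ref{escape}). For a steady state the terms of the sum would be equal to a constant, which is positive for large $\varrho$.
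\end{proof}

\subsection{The case of a convex outer wall. Condensation.}

We now assume also that $\partial\Omega\setminus S$ carries no complete gliding geodesic. The next proposition says that the wall removes exactly the energy which the noise supplies to one degree of freedom.

\begin{proposition}\label{Rate}
For every initial state, $\EE|D_T-2T|=o(T)$ as $T\to\infty$.
\end{proposition}

\begin{proof}
Since $D$ is monotone, we may take $T$ to be an integer. Fix $\varrho\geq\max(R_0,1)$. Let $J_j=0$ if $Z_j\in\cG$ and $|V_j|\geq\varrho$, and let $J_j=1$ otherwise. We first show that
\begin{equation}
\sum_{j=0}^T\EE J_j=o(T). \label{outside}
\end{equation}
Consider a starting point with a large speed $R$. If $\theta\le\frac12$ and $\theta<\sigma$, we apply Lemma \ref{Steps} (ii) at the time $\theta$. Together with Proposition \ref{PropDiss}, this gives
\[
\EE J_1\le CR^{-b}(1+\EE D_1).
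\]
By the Markov property we obtain, for every large $\varrho'$,
\[
\sum_{j=1}^T\EE J_j\le\sum_{j=0}^T\PP(|V_j|\le\varrho')+C(\varrho')^{-b}(T+\EE D_T).
\]
By (\ref{energy}), $\EE D_T\le|V_0|^2+2NT$. Hence (\ref{outside}) follows from (\ref{escape}), letting $T\to\infty$ and then $\varrho'\to\infty$.

Let $\Delta_j=D_{j+1}-D_j$. By Lemma \ref{Steps} (iii), applied at the time $j-1$,
\begin{equation}
\sum_{j=1}^T\EE\big[(1-J_{j-1})|\Delta_j-2|\big]\le C\varrho^{-a}T. \label{inside}
\end{equation}
For the remaining terms we use (\ref{energy}) and we sum by parts:
\begin{align*}
\sum_{j=1}^T\EE[J_{j-1}\Delta_j]&=\sum_{j=1}^T\EE\big[J_{j-1}\big(2N+|V_j|^2-|V_{j+1}|^2\big)\big]\\
&\le2N\sum_{j=0}^T\EE J_j+\EE|V_1|^2+\sum_{j=2}^T\EE\big[(1-J_{j-2})J_{j-1}|V_j|^2\big].
\end{align*}
In the last sum we condition on $Z_{j-2}$. If $|V_{j-2}|\le2\varrho$, the conditional expectation is at most $C\varrho^2$. If $J_{j-2}=0$ and $R=|V_{j-2}|>2\varrho$, then $J_{j-1}=1$ only on the exceptional event of Lemma \ref{Steps} (ii). In this case the conditional expectation is at most $CR^2e^{-R^a/2}\le C/\varrho$. By (\ref{escape}) and (\ref{outside}),
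\[
\sum_{j=1}^T\EE[J_{j-1}\Delta_j]\le CT/\varrho+o(T).
\]
Together with (\ref{inside}) and (\ref{outside}), this gives $\limsup T^{-1}\EE|D_T-2T|\le C\varrho^{-a}$. Since $\varrho$ is arbitrarily large, the result follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{ThCond}]
Nonexistence was proved in Proposition \ref{Escape}. If $N=2$, each inner boundary curve has total curvature $-2\pi$, so it is not a gliding geodesic. For the remaining assertions we may assume that $P_0$ is a Dirac mass, by dominated convergence and the bound $\EE|V_t|^2\le|V_0|^2+2Nt$.

The asymptotics of the energy follows from (\ref{energy}) and Proposition \ref{Rate}. Let $Q_T(t)=|V_{Tt}|^2/T$. Since $D$ is monotone, $D_{Tt}/T\to2t$ in probability, locally uniformly in $t$. Hence
\[
Q_T(t)=2(N-1)t+M_T(t)+o(1),
\]
where $M_T$ is a continuous martingale with quadratic variation $8\int_0^tQ_T$. By (\ref{tail}), all the moments of $Q_T$ are bounded on compact intervals. Therefore $Q_T$ is tight, and it converges in law to the solution $Q$ of (\ref{BESQ}) with $Q(0)=0$. In particular $|V_T|^2/(2T)$ converges in law to a chi-square variable with $N-1$ degrees of freedom.

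It remains to prove (\ref{Cond}). Given $\eps>0$, we choose $\kappa,\lambda\in(0,1)$ such that $\min_{[1-\lambda,1]}Q>\kappa^2$ with probability greater than $1-\eps$. For large $t$ we then have $|V|\geq\kappa\sqrt t$ on $[(1-\lambda)t,t]$ with probability at least $1-\eps$. By (\ref{outside}) there are integers $j_t\in[(1-\lambda)t,t-2]$ such that $\PP(Z_{j_t}\in\cG)\to1$.

The probability that, for some integer $j\le t$, we have $Z_j\in\cG$ and $|V_j|\geq\kappa\sqrt t$, but the conclusion of Lemma \ref{Steps} (ii) fails on $[j,j+2]$, is at most $2(t+1)\exp(-(\kappa\sqrt t)^a)$. This tends to zero. Hence, with probability at least $1-\eps-o(1)$, we have $Z_j\in\cG$ for all integers $j\in[j_t,t]$, and (\ref{fine}) applies from the time $\lfloor t\rfloor-1$. It gives
\[
\dist(X_t,S)\le(\kappa\sqrt t)^{-\frac32-a},\qquad|U_t|\le(\kappa\sqrt t)^{-\frac12-a},
\]
and (\ref{Cond}) follows.
\end{proof}

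\subsection{Planar domains.}

\begin{proof}[Proof of Theorem \ref{Th2D}]
In the plane, a complete gliding geodesic is a boundary curve whose curvature is everywhere nonnegative. The inner curves do not have this property, and $S$ has it if and only if it is convex. Thus everything follows from Theorems \ref{ThSteady} and \ref{ThCond}, except the limit of the spatial distribution in (ii).

Fix $T\geq1$, and let the process start from $\cG$ with speed $R\to\infty$. Let $\ell_t\in\R/|S|\mathbb Z$ be the arc length coordinate of the projection of $X_t$ on $S$. Let $e(X_t)$ be the unit tangent vector at that point, where $e$ is extended away from $S$ as any measurable unit vector field. We put $Y=V\cdot e(X)$ and $dW=e(X)\cdot dB$. By Lemma \ref{Steps} (ii) and (\ref{tangential}), with probability tending to one, $Y$ is continuous and $R/4\le|Y|\le2R$ on $[1,T+1]$, and on this interval
\[
\dot\ell_t=Y_t+O(R^{-1/2}),\qquad Y_t^2-Y_1^2=2\sqrt2\int_1^tY\,dW+O(1).
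\]
The second relation shows first that $\sup|Y_t-Y_1|$ is bounded in probability, and then that $Y_t-Y_1-\sqrt2(W_t-W_1)$ tends to zero uniformly, in probability. Therefore
\[
\ell_{T+1}=\ell_1+TY_1+\sqrt2\int_1^{T+1}(W_t-W_1)\,dt+o(1)
\]
in probability. The third term is Gaussian, has variance $\frac23T^3$, and is independent of the first two. Hence, for each integer $k\neq0$,
\[
\big|\EE\exp(2\pi ik\,\ell_{T+1}/|S|)\big|\le e^{-cT^3}+o(1)\qquad\text{as }R\to\infty,
\]
uniformly in the starting point.

For an arbitrary solution, Theorem \ref{ThCond} shows that $\PP(Z_{t-T-1}\in\cG,\ |V_{t-T-1}|\geq R)\to1$ as $t\to\infty$, for every $R$. We apply the Markov property at the time $t-T-1$, and we let $t$, $R$ and $T$ tend to infinity, in this order. All the nonzero Fourier coefficients of the law of $\ell_t$ tend to zero. Together with (\ref{Cond}), this concludes the proof.
\end{proof}

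\subsection{Some examples.}\label{Examples}

\begin{remark}
Let $\Omega$ be as in Theorem \ref{Th2D} (i), and suppose that no line is tangent to $\partial\Omega$ at two different zeros of the curvature. Then (\ref{Unif}) holds. Indeed, a lossless ray follows the wall near a contact point of positive curvature, and it is straight near a contact point of negative curvature. It can therefore join or leave the wall only at a zero of the curvature. Under our assumption it consists of at most one arc and two segments, so its length is bounded.
\end{remark}

\begin{remark}
Suppose that $\Omega$ is invariant under the rotations of the $(x_1,x_2)$ plane. Then there is no steady state, even if $S$ is not convex. The angular momentum $\mathsf L=X_1V_2-X_2V_1$, where the indices denote coordinates, is not affected by collisions. In a steady state we would thus have $\EE[\phi''(\mathsf L)(X_1^2+X_2^2)]=0$ for all $\phi\in C_c^2(\R)$. A finite measure on $\R$ whose second derivative vanishes is zero. Hence $X_1=X_2=0$ almost surely, which contradicts Lemma \ref{Minor}.
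\end{remark}

\begin{remark}
A small corrugation of the ball produces a steady state in any dimension. For fixed $M$ and $\eps\to0$, the analytic domains
\[
\Omega_\eps=\Big\{x:\ \tfrac12|x|^2+M\eps^2\sum_{i=1}^N2^{-i}\cos(x_i/\eps)<\tfrac12\Big\}
\]
converge in $C^1$ to the unit ball. The normal curvature in a unit tangent direction $\omega$ has the sign of $1-M\sum_i2^{-i}\omega_i^2\cos(x_i/\eps)$.

For any phases $\phi_i$, the function $t\mapsto\sum_i2^{-i}\omega_i^2\cos(\phi_i+\omega_it)$ has mean zero. It is not identically zero, because $2^{-i}>\sum_{i<j\le N}2^{-j}$ prevents the cancellation of terms with equal frequencies. By compactness, its maximum over a fixed interval $[0,T]$ is at least some $c>0$, uniformly in $\omega$ and $\phi$. Fix $M>1/c$. The geodesics of $\partial\Omega_\eps$ have bounded curvature, so after magnification by $1/\eps$ they converge locally in $C^1$ to straight lines. For small $\eps$, therefore, no geodesic of length $\eps T$ is gliding, and Theorem \ref{ThSteady} applies to $\Omega_\eps$.
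\end{remark}

\end{document}
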